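\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title[Formation of high-velocity tails]{On the formation of high-velocity tails in diffusively excited granular media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a space-homogeneous gas of inelastic hard spheres heated by a random forcing, in any dimension $N\ge2$ and with any restitution coefficient $0\le\alpha<1$. We prove that every solution of the Boltzmann equation is asymptotic to
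$\Phi(t-|v|^{1/2},v/|v|)\,|v|^\kappa\exp(-\frac23|v|^{3/2})$
in each region $t-|v|^{1/2}\ge\tau>0$. The exponent $\kappa$ is explicit, and $\Phi$ is bounded above and below independently of the initial datum. The statement fails for $\tau<0$. We also determine the transition to the Maxwellian as $\alpha\to1$. If $T$ is the steady temperature, then after a time of order $T$ the distribution is Gaussian, in the logarithmic sense, up to the speed $T^2$, and $\log\Phi\sim T^3/6$.
\end{abstract}
\maketitle

\section*{Introduction}

A gas of inelastic grains stays in motion only if energy is supplied to it. The simplest model of such a supply subjects each grain to an independent white noise \cite{WM,NE}. For a space-homogeneous gas of hard spheres it leads to the equation
\begin{equation}\label{be}
\partial_tf-\Delta f=Q(f,f),\qquad v\in\R^N,\quad t>0,
\end{equation}
where $N\ge2$ and $Q$ is the collision operator with restitution coefficient $\alpha\in[0,1)$. We normalize the mass to $1$ and the mean velocity to $0$.

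Fast particles are far more numerous in this gas than in a Maxwellian one. By neglecting the gain term, van Noije and Ernst \cite{NE} predicted the steady tail $\exp(-\frac23|v|^{3/2})$. Ernst, Trizac and Barrat \cite{ETB} computed formally the first correction, which comes from the gain term and affects the algebraic prefactor.

The rigorous theory is due to Gamba, Panferov and Villani \cite{GPV}, who constructed smooth time-dependent and steady solutions. They bounded the steady ones below by $Ke^{-a|v|^{3/2}}$, for some $a>0$, and conjectured an upper bound of the same type. For time-dependent solutions they obtained the lower bound $Ke^{-bt-a|v|^{3/2}}$, provided that the initial datum already has such a tail. They also asked for a quantitative description of the transition to the Maxwellian as $\alpha\to1$. Bobylev, Gamba and Panferov \cite{BGP} showed that steady states have a finite moment $\int fe^{a'|v|^{3/2}}$. For $\alpha$ close to $1$ and a class of cross-sections which includes three-dimensional hard spheres, Mischler and Mouhot \cite{MM} proved that the steady state is unique, exponentially stable and close to a Maxwellian. Their estimates do not locate the crossover between the two kinds of decay, which is discussed on a formal level in \cite{BBRTW,BTE}. For pointwise bounds in the absence of forcing we refer to \cite{AJL}.

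The aim of this paper is to describe how the tail is created from arbitrary data, and how it depends on $\alpha$. Set $\jap v=(1+|v|^2)^{1/2}$ and
\begin{equation}\label{A}
\cA(v)=\jap v^\kappa e^{-\frac23|v|^{3/2}},\qquad
\kappa=\frac{(N-1)(1-\alpha)^2}{2(1+\alpha)(3-\alpha)}-\frac14 .
\end{equation}
Our first result (Theorem \ref{main}) is that every solution satisfies
\[
f(t,v)=\cA(v)\Big[\Phi\Big(t-\sqrt{|v|},\frac v{|v|}\Big)+O(\jap v^{-\mu_1})\Big]
\qquad\text{for }t-\sqrt{|v|}\ge\tau>0,
\]
with $\mu_1>0$ and $C^{-1}\le\Phi\le C$. No constant depends on the solution. The tail thus spreads behind the front $|v|=t^2$. Beyond this front the behaviour does depend on the datum: it can be much heavier than $\cA$, or Gaussian for all times (Proposition \ref{sharp}). For a steady state the theorem contains the upper bound conjectured in \cite{GPV}.

Our second result (Theorem \ref{elastic}) answers the question about the elastic limit. Let
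\begin{equation}\label{T}
\begin{gathered}
T=\Big(\frac{N\,\Gamma(\frac N2)}{(1-\alpha^2)\,\Gamma(\frac{N+1}2)}\Big)^{2/3},\\
I_T(r)=\begin{cases}r^2/(2T),&r\le T^2,\\ \frac23r^{3/2}-\frac16T^3,&r\ge T^2.\end{cases}
\end{gathered}
\end{equation}
Here $T$ is the temperature of the Maxwellian for which heating and dissipation balance. We show that
\[
\log f(t,v)=-I_T(|v|)+\kappa\log\jap v+o(T^3)
\]
as $\alpha\to1$ and $(t-\sqrt{|v|})/T\to\infty$, uniformly over all velocities and all solutions.

We pass from exponential moments to pointwise bounds by a comparison principle, as is done in \cite{GPV2} for elastic collisions. The creation of exponential moments is in the spirit of \cite{BGP,ACGM}, and the Gaussian lower bound refines the spreading argument of Pulvirenti and Wennberg \cite{PW}. The leading term in Lemma \ref{gain} is the one found formally in \cite{ETB}. To these we add weights and barriers that travel with the front, and a maximum principle along the curves $t-\sqrt{|v|}=\text{const}$.

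Section 1 fixes the notation and gives two comparison tools. Section 2 deals with exponential moments. In Section 3 we analyze the gain term at high velocities and construct the barriers, which yield upper bounds in Section 4. The asymptotics of the tail are proved in Section 5, and the elastic limit is treated in Section 6.

\section{Preliminaries}

\subsection{The collision operator}
Set $\beta=\frac{1+\alpha}2$ and $\eps=1-\beta\in(0,\frac12]$. A collision with relative velocity $u=v-v_*$ and impact direction $n\in S^{N-1}$ produces the velocities $v'=v-\beta(u\cdot n)n$ and $v_*'=v_*+\beta(u\cdot n)n$. They satisfy
\begin{equation}\label{coll}
|v'|^2+|v'_*|^2=|v|^2+|v_*|^2-2\beta\eps(u\cdot n)^2,\qquad
|v'|^2\le|v|^2+\beta|v_*|^2 .
\end{equation}
The inequality holds because $v'\cdot n=\eps\,v\cdot n+\beta\,v_*\cdot n$. We normalize the uniform measure $dn$ by $\int|u\cdot n|\,dn=|u|$, as in \cite{GPV}. Under $dn$, the cosine $c=u\cdot n/|u|$ has density $\frac{N-1}2(1-c^2)^{(N-3)/2}$. Then $Q(f,f)=Q^+(f,f)-\nu f$, where $\nu=\nu_f=f*|\cdot|$ and
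\[
\int Q^+(U,g)\,\psi\,dv=\iiint U(v)g(v_*)\psi(v')\,|u\cdot n|\,dn\,dv\,dv_* .
\]
For fixed $v_*$ and $n$, the map $v\mapsto v'$ is affine with determinant $\eps$. Hence
\begin{equation}\label{strong}
\begin{gathered}
Q^+(U,g)(v)=\eps^{-2}\iint U(x)\,g(w)\,|(v-w)\cdot n|\,dn\,dw,\\
x=v+\beta yn,\qquad y=(v-w)\cdot n/\eps .
\end{gathered}
\end{equation}
In these variables
\begin{equation}\label{x}
|x|^2=|v|^2+(1-\eps^2)y^2+2\beta y\,(w\cdot n),\qquad |v|^2\le|x|^2+\beta|w|^2 .
\end{equation}
Throughout the paper we write
\[
r=|v|,\qquad \omega=v/r,\qquad s=t-\sqrt r,\qquad \kappa_1=\frac{N-1}{1-\eps^2}.
\]
The exponent in \eqref{A} is determined by $2\kappa+N-\frac12=\kappa_1$.

\subsection{Solutions and their energy}
By a \emph{solution} we mean a nonnegative $f\in C^\infty((0,\infty),\mathcal S(\R^N))$ which satisfies \eqref{be} and has unit mass and zero mean. Nothing is required at $t=0$. For $0<\alpha<1$, Theorem 5.1 of \cite{GPV} provides a solution for each normalized datum $0\le f_0\in L^2$ with a finite moment of order $\max\{2,\frac{N+2}4\}$, and Theorem 5.2 there provides a steady solution. Other masses and diffusion coefficients are recovered by scaling \cite[Section 1.5]{GPV}. Our constants never depend on the solution.

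The energy $E=\int f|v|^2$ satisfies
\begin{equation}\label{energy}
E'=2N-\frac{1-\alpha^2}{2(N+1)}\iint ff_*|u|^3\,dv\,dv_* .
\end{equation}
The double integral is at least $(2E)^{3/2}$, so $E(t)\le C(1+t^{-2})$. Jensen's inequality also gives
\begin{equation}\label{nu}
r\le\nu(t,v)\le(r^2+E)^{1/2}.
\end{equation}

\subsection{Two comparison tools}
Given a solution $f$, we set
\[
\cP U=\partial_tU-\Delta U+\nu U-Q^+(U,f),
\]
so that $\cP f=0$.

\begin{lemma}\label{comp}
Let $g$ be smooth and rapidly decaying for $t\ge t_1>0$. Let $U\ge0$ be bounded, continuous, and of class $C^{1,2}$ for $r\ge R$. Suppose that $g\le U$ at $t=t_1$ and for $r\le R$, and that $\cP g\le\cP U$ for $r>R$. Then $g\le U$ for all $t\ge t_1$.
\end{lemma}

\begin{proof}
By Kato's inequality, the rapidly decaying function $W=(g-U)_+$ satisfies $\partial_tW-\Delta W\le Q^+(W,f)-\nu W$ in the sense of distributions. The right-hand side has integral zero, so $\int W$ does not increase.
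\end{proof}

\begin{lemma}\label{path}
Suppose that $E\le E^*$ on $[t_0,t]$. For each $x$, let $X_x$ be a Lipschitz path with $X_x(t_0)=x$ and $X_x(t)=v$, depending measurably on $x$. Then
\[
f(t,v)\ge(4\pi(t-t_0))^{-N/2}\int f(t_0,x)\,e^{-\mathcal L(x)}\,dx,
\]
where
\[
\mathcal L(x)=\int_{t_0}^t\Big[\tfrac14|\dot X_x|^2+\big(|X_x|^2+E^*+2N(t'-t_0)\big)^{1/2}\Big]dt' .
\]
\end{lemma}

\begin{proof}
Let $B$ be the Brownian bridge with generator $\Delta$ that vanishes at $t_0$ and $t$. Since $\partial_tf\ge\Delta f-\nu f$, the Feynman--Kac and Cameron--Martin formulas give the inequality with $e^{-\mathcal L(x)}$ replaced by
\[
\mathbb E\exp\Big(-\tfrac14\int|\dot X_x|^2-\tfrac12\int\dot X_x\cdot dB-\int\nu(t',X_x+B)\Big).
\]
Now use Jensen's inequality, \eqref{nu}, and $\mathbb E|B(t')|^2\le2N(t'-t_0)$.
\end{proof}

Take $t_0=t-\tau/2$ and straight paths from the ball $|x|^2\le2E^*$, which carries at least half of the mass. This gives
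\begin{equation}\label{pos}
f(t,v)\ge c_\tau e^{-C_\tau r^2},\qquad t\ge\tau>0 .
\end{equation}

\section{Moment inequalities}

\subsection{A Povzner-type inequality}
Let $\varphi\in C^1([0,\infty))$ with $\varphi(0)=0$. We call $P=\varphi'$ its \emph{slope}, and we put $\lambda(r)=rP(r)$. We say that $\varphi$ is \emph{admissible} if $P\ge0$ and $P/r$ is nonincreasing. Then $\varphi$ is a concave function of $r^2$, and
\[
\lambda/2\le\varphi,\qquad \Delta\varphi(|v|)\le NP/r .
\]
A \emph{profile} is an admissible function which is also convex in $r$. For a profile we have $\varphi\le\lambda$ and, by \eqref{x},
\begin{equation}\label{sub}
\varphi(|v|)\le\varphi(|x|)+\varphi(\sqrt\beta|w|)\le\varphi(|x|)+\sqrt\beta\,\varphi(|w|).
\end{equation}

\begin{lemma}\label{povz}
Let $q=\frac{1+\beta}2$. There are a constant $C$ and a bounded function $\gamma_0(\lambda)$ decreasing to $0$, both depending only on $N$, such that for every admissible $\varphi$
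\[
\int Q^+(f,f)e^\varphi\le Y_*\int fe^\varphi\,r\,\gamma(\lambda),
\]
where $Y_*=\int fe^{q\lambda/2}$ and $\gamma(\lambda)=\min\{\gamma_0(\lambda),C/(\eps\lambda)\}$.
\end{lemma}

\begin{proof}
In this proof $r$ and $r_*$ denote the larger and the smaller of $|v|$, $|v_*|$. Averaging the two relations \eqref{coll}, we get
\[
|v'|^2\le r^2+qr_*^2-Z/2,\qquad Z=|v_*'|^2+\eps(u\cdot n)^2 .
\]
We use the tangent line of $\varphi$, as a function of the squared speed, at $r^2$. Since $\lambda(r)/r^2\le\lambda(r_*)/r_*^2$, this gives
\[
\varphi(|v'|)\le\varphi(r)+\tfrac q2\lambda(r_*)-\lambda(r)Z/(4r^2).
\]
It remains to show that $\int e^{-\lambda Z/4r^2}|u\cdot n|\,dn\le\frac12r\gamma(\lambda)$.

The velocity $v_*'$ is within distance $|u|$ of both $v$ and $v_*$. If $|u|\le r/2$, then $|v_*'|\ge r/2$ and the integral is at most $re^{-\lambda/16}$.

If $r/2\le|u|\le2r$, the integral is at most $2r\int|c|e^{-\eps\lambda c^2/16}dn\le Cr/(\eps\lambda)$. For the other bound, write $v_*'=v_*+\frac\beta2(u+|u|\sigma)$. Under $|c|\,dn$, the unit vector $\sigma$ has an integrable density which depends only on its angle with $u$. The condition $|v_*'|\le\eta r$ confines $\sigma$ to a set of diameter at most $16\eta$, whose measure tends to $0$ with $\eta$, uniformly in $v,v_*,\alpha$. Outside this set the exponential is at most $e^{-\lambda\eta^2/4}$. We take $\eta=\lambda^{-1/4}$.
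\end{proof}

Consequently, for a time-dependent admissible weight, $Y=\int fe^\varphi$ satisfies
\begin{equation}\label{Y}
Y'\le\int fe^\varphi\Big[\partial_t\varphi+P^2+\frac{NP}r-r+Y_*\,r\gamma(\lambda)\Big]dv,
\end{equation}
provided that $fe^\varphi$ decays rapidly.

\subsection{Creation of exponential moments}

\begin{proposition}\label{mom}
Let $S(t,\cdot)$, $t\ge t_0$, be profiles whose slope $P$ is locally Lipschitz in $(t,r)$. Assume that
\[
P\le\Lambda r,\qquad \partial_tS+P^2\le r+\Lambda,\qquad E\le\Lambda,\qquad \int f(t_0)e^{S(t_0)}\le\Lambda .
\]
Then $\sup_{t\ge t_0}\int fe^{\theta S}\le C(N,\alpha,\Lambda,\theta)$ for each $0<\theta<1$.
\end{proposition}

\begin{proof}
Let $\varphi$ be the admissible function with slope $\theta\min\{P,M/r\}$, so that $e^\varphi$ grows polynomially. We obtain bounds independent of large $M$, and then let $M\to\infty$. If $r_M$ is the radius at which $rP=M$, then $\partial_t\varphi(r)=\theta\,\partial_tS(\min\{r,r_M\})$. Therefore $\partial_t\varphi+(\partial_r\varphi)^2\le\theta(r+\Lambda)$.

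Suppose that $Y_*\le K$. Choose $L$ with $K\gamma_0(L)\le\frac{1-\theta}2$, and let $\theta M\ge L$. On the set $\{\lambda<L\}$ there is no truncation, so $\varphi\le L$ there. Thus \eqref{Y} gives
\begin{equation}\label{Y2}
Y'\le CK\sqrt\Lambda\,e^L+\int fe^\varphi\Big((N+1)\Lambda-\frac{1-\theta}2\,r\Big).
\end{equation}

First let $\theta\le\frac12$ and $K=\Lambda+3$. Since $Y_*\le Y$, as long as $Y\le K$ we have, for every $R$,
\[
Y'\le C_0-\tfrac R4\big(Y-e^{\theta\Lambda R^2/2}\big),
\]
with $C_0$ independent of $\theta$ and $R$. Take $R=8C_0$, and $\theta$ so small that the exponential is at most $2$. Then $Y$ never reaches $K$, which proves the claim for small $\theta$.

If the claim holds for $q\theta$, then $Y_*\le\int fe^{q\theta S}\le K$ for some $K$. Since $\varphi\le\Lambda r^2/2$, \eqref{Y2} gives $Y'\le C-Y$, so the claim holds for $\theta$. As $q<1$, finitely many steps suffice.
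\end{proof}

Define
\[
J(t,r)=\int_0^r\min\{\sqrt\rho,t\}\,d\rho=\begin{cases}\frac23r^{3/2},&r\le t^2,\\ tr-\frac13t^3,&r\ge t^2.\end{cases}
\]
The profiles with slope $\min\{r,\sqrt r,t-\tau\}$ vanish at $t=\tau$ and satisfy $\partial_tS+P^2\le r$. They differ from $J(t-\tau,r)$ by at most $1/6$. Hence
\begin{equation}\label{expmom}
\int f(t,v)\,e^{\theta J(t-\tau,r)}\,dv\le C_{\tau,\theta},\qquad t\ge\tau>0,\quad\theta<1 .
\end{equation}

\subsection{A priori regularity}

\begin{lemma}\label{reg}
For each $\tau>0$ there are $a,C>0$ such that, for $t,t'\ge\tau$,
\[
f(t,v)\le Ce^{-ar},\qquad |f(t,v)-f(t',w)|\le C\big(|v-w|+|t-t'|^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $L^p_k$ be the Lebesgue space with weight $\jap v^k$. By \eqref{strong} and Minkowski's inequality,
\[
\|Q(f,f)\|_{L^p_k}\le C\|f\|_{L^p_{k+1}}\|f\|_{L^1_{k+1}} .
\]
All $L^1_k$ norms are bounded away from $t=0$ by \eqref{expmom}. Duhamel's formula for the heat equation turns bounds in all $L^p_k$ into bounds in all $L^{\tilde p}_k$ at slightly later times, when $1/\tilde p=1/p-1/N$. After $N$ steps, $f$ and $Q(f,f)$ are bounded, and the second estimate follows. It implies $f(t,v)^{N+1}\le C\int_{B(v,1)}f(t)$, so \eqref{expmom} gives the first one.
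\end{proof}

\section{The gain term at high velocities and the barriers}

No constant in this section depends on $\alpha$. This will be used in Section~6.

\subsection{Asymptotics of the gain term}
Fix $0<h\le1$ and a profile $S$. Consider a velocity $v$ with $p=S'(r)\in[h,\sqrt r]$, and set $\ell=\sqrt{r/p}\ge r^{1/4}$. The \emph{near part} of the integral \eqref{strong} is the part where $|w|\le r^{1/8}$ and $|y|\le r^{1/8}\ell$. The rest is the \emph{far part}. For $g\ge0$ we define a measure $j_v$ by writing the near part as
\[
e^{-S(r)}\int U(x)e^{S(|x|)}\,j_v(dx).
\]
With a small constant $c>0$, we also set
\[
\cE[g]=\eps^{-N-2}\Big(e^{-cr^{1/8}}\int g+\int_{|w|>r^{1/8}}g\,e^{\sqrt\beta S(|w|)}|w|^{8N+8}dw\Big).
\]

\begin{lemma}\label{gain}
For $r\ge R_0(N,h)$ the following statements hold, with constants depending on $N$ and $h$.

{\rm(i)} On the support of $j_v$ we have $|x-v|\le r^{1/8}\ell$ and $-r^{-3/4}\le|x|-r\le2r^{1/4}/p$.

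{\rm(ii)} The mass of $j_v$ is $\frac{\kappa_1}p\,(1+O(r^{-1/8}))\int_{|w|\le r^{1/8}}g$.

{\rm(iii)} If $|U(x)|\le\jap x^be^{-S(|x|)}$ with $|b|\le N$, the far part is at most $C\cE[g]\jap v^be^{-S(r)}$ in absolute value.
\end{lemma}

\begin{proof}
In the near part, \eqref{x} gives $-|w|^2\le|x|^2-r^2\le3r^{1/4}\ell^2$, which implies (i).

Put $y=\ell z$. Convexity of $S$ in $r$ and concavity in $r^2$ give
\begin{equation}\label{sand}
p(|x|-r)\le S(|x|)-S(r)\le\frac{p(|x|^2-r^2)}{2r}=\frac{1-\eps^2}2z^2+\frac{\beta z\,(w\cdot n)}\ell .
\end{equation}
In the near part the two bounds differ by $p(|x|-r)^2/2r=O(r^{-1/2})$, and the last term is at most $|z|r^{-1/8}\le1$ in absolute value. For fixed $w$, the image of $\eps^{-2}|(v-w)\cdot n|\,dn$ under $n\mapsto y$ is
\[
\frac{N-1}{2|v-w|}\,|y|\Big(1-\frac{\eps^2y^2}{|v-w|^2}\Big)^{\frac{N-3}2}dy=\frac{N-1}{2p}\,\big(1+O(r^{-3/4})\big)|z|\,dz .
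\]
Since $\int|z|e^{-(1-\eps^2)z^2/2}dz=2/(1-\eps^2)$, we obtain (ii).

For (iii), recall that $\int|(v-w)\cdot n|\,dn=|v-w|$. If $|w|\le r^{1/8}$ and $|z|>r^{1/8}$, then $|x|^2-r^2\ge y^2/2$. The first inequality in \eqref{sand} then yields
\[
S(|x|)-S(r)\ge c\min\{z^2,p|y|\}\ge c|z| .
\]
Also $\jap x^b\le C\jap v^b(1+|y|)^N$. This region therefore contributes the first term of $\cE$. If $|w|>r^{1/8}$, we use \eqref{sub} together with $|v-w|\le2|w|^8$ and $\jap x^b\le C\eps^{-N}|w|^{8N}\jap v^b$. This gives the second term.
\end{proof}

We shall apply the lemma with $g=f(t)$, at points $(t,v)$ where
\begin{equation}\tag{H}
\cE[f(t)]\le r^{-2}\qquad\text{and}\qquad\nu(t,v)\le r+r^{-5/8}.
\end{equation}
Whatever the profile, (H) implies $\int_{|w|>r^{1/8}}f\le r^{-2}$.

\subsection{Barriers with a moving front}
Given $t_1$ and $\vartheta_1\ge h$, we define for $t\ge t_1$
\[
\eta(t)=\tfrac h2(1+t-t_1)^{-3/2},\qquad \vartheta(t)=\vartheta_1+\int_{t_1}^t(1-\eta).
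\]
Let $\chi(z)=z$ for $z\le0$ and $\chi(z)=h(1-e^{-z/h})$ for $z\ge0$, and set
\begin{equation}\label{barrier}
P(t,r)=\vartheta+\chi(\sqrt r-\vartheta),\qquad S(t,r)=\int_0^rP .
\end{equation}
As a function of $\sqrt r$, the slope $P$ is increasing, concave and zero at the origin. So $S(t,\cdot)$ is a profile. Moreover
\begin{equation}\label{Pb}
\begin{gathered}
\min\{\sqrt r,\vartheta\}\le P\le\min\{\sqrt r,\vartheta+h\},\\
\vartheta_1+(t-t_1-h)_+\le\vartheta\le\vartheta_1+t-t_1 .
\end{gathered}
\end{equation}
For $0\le\delta\le1$ we put $U_\delta=\jap v^\kappa A_\delta(r)e^{-S}$. Here $A_\delta=1$ for $r\le1$, while for $r\ge1$
\[
A_0=2-r^{-1/16},\qquad A_\delta=r^\delta\quad(\delta>0).
\]

\begin{lemma}\label{super}
Let $m=rA_\delta'/A_\delta$. If $r\ge R_1(N,h,\delta)$ and {\rm(H)} holds, then $\cP U_\delta\ge mU_\delta/P$.
\end{lemma}

\begin{proof}
Write $\rho=\sqrt r$, $d=\rho-P\ge0$ and $\Sigma=r-P^2-\partial_tS$. On the support of $j_v$, the factor $\jap x^\kappa A_\delta(|x|)$ varies by a relative amount $O(r^{-3/4})$. A direct computation and Lemma \ref{gain} therefore give
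\[
\frac{\cP U_\delta}{U_\delta}\ge\Sigma+\partial_rP+(N-1+2\kappa+2m)\frac Pr-\frac{\kappa_1}P\big(1+Cr^{-1/8}\big)-\frac C{r^2}.
\]
We have $\partial_rP=\chi'/2\rho$, $N-1+2\kappa=\kappa_1-\frac12$ and $1/P\le1/\rho+Cd/\rho$. Hence
\begin{equation}\label{PU}
\frac{\cP U_\delta}{U_\delta}\ge\Sigma+\frac{2m}\rho-\frac{1-\chi'}{2\rho}-\frac{Cd}\rho-C\rho^{-5/4}.
\end{equation}

To bound $\Sigma$ below, let $Z=\int_0^\rho2\xi\,(1-\chi'(\xi-\vartheta))\,d\xi$. Then $\partial_tS=(1-\eta)Z$, and $r-P^2\ge Z$ because $P\le\rho$. Both factors under the integral are nondecreasing, so Chebyshev's inequality gives $Z\ge\rho d$. If $d>0$, then $\rho>\vartheta\ge t-t_1$, and so $\eta\ge c\rho^{-3/2}$. In all cases
\[
\Sigma\ge\eta\rho d\ge c\rho^{-1/2}d .
\]
The inequality $(1-e^{-z})^2\le2(z-1+e^{-z})$ for $z\ge0$ shows that $(1-\chi')^2\le2d/h$. For large $\rho$ it follows that
\[
\frac{1-\chi'}{2\rho}\le\frac\Sigma4+C\rho^{-3/2},\qquad\frac{Cd}\rho\le\frac\Sigma4 .
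\]
Since $c\rho^{-1/8}\le m\le1$, the right-hand side of \eqref{PU} is at least $\Sigma/2+m/\rho\ge m/P$ for large $\rho$.
\end{proof}

\subsection{The equation for the ratio}
Let $F=f/\cA$. Let $\tilde j_v$ be $(\jap x/\jap v)^\kappa j_v$, where $j_v$ is built from $g=f(t)$ and the profile $\frac23r^{3/2}$. We introduce the operator
\[
\cM W=\partial_tW-\Delta W-2\nabla\log\cA\cdot\nabla W-\int\big(W(t,x)-W(t,v)\big)\,\tilde j_v(dx).
\]
Since $\Delta\cA/\cA=r-\kappa_1r^{-1/2}+O(r^{-2})$, Lemma \ref{gain}(ii) shows that under (H)
\begin{equation}\label{MF}
\cM F=VF+\mathcal R,\qquad|V|\le Cr^{-5/8},
\end{equation}
where $\cA\mathcal R\ge0$ is the far part of $Q^+(f,f)$.

The measure $\tilde j_v$ has mass $O(r^{-1/2})$. By Lemma \ref{gain}(i), on its support $r$, $s$ and $\omega$ change by $O(r^{-1/4})$, $O(r^{-3/4})$ and $O(r^{-5/8})$ respectively. The principal part of $\cM$ is $\partial_t+2\sqrt r\,\partial_r$, which annihilates $s$ and $\omega$. So for large $r$
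\begin{equation}\label{Mtest}
\cM r^{-1/16}\le-\tfrac1{10}r^{-9/16},\qquad\cM\log r\ge0,\qquad\cM\Psi(s,\omega)=O(1/r),
\end{equation}
whenever the first and second derivatives of $\Psi$ are bounded near the point considered. Finally, $\cM W\ge0$ at a point $(t,v)$ where $W$ attains its maximum over a set containing a backward neighbourhood of $(t,v)$ and $\{t\}\times\operatorname{supp}\tilde j_v$.

\begin{lemma}\label{low}
Let $0<\tau\le1$, $s_1>0$ and $R\ge R_2(N,\tau)$. Assume that {\rm(H)} holds for $r\ge R$, $s\ge s_1$, and that $F\ge c_0$ for $R-1\le r\le R$, $s\ge s_1$. Then $F\ge c_0\tau/8$ for $r\ge R$, $s\ge s_1+\tau$.
\end{lemma}

\begin{proof}
Let $G=\frac{c_0}2(1+r^{-1/16}-e^{s_1+\tau/2-s})$. For $R$ large, $G\le F$ on the part of $\{r\ge R-1\}$ where $r\le R$ or $s\le s_1$. Suppose that $G-F$ has a positive maximum on the compact set $\{r\ge R,\ s\ge s_1,\ t\le t^*\}$. At that point $F\le c_0$, so \eqref{MF} and \eqref{Mtest} give
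\[
0\le\cM(G-F)\le c_0\big(-\tfrac1{20}r^{-9/16}+Cr^{-5/8}\big)<0 .
\]
This is absurd. Hence $F\ge G$, and $G\ge c_0\tau/8$ for $s\ge s_1+\tau$.
\end{proof}

\section{Upper bounds and stability}

In this section and the next, constants may depend on $N$, $\alpha$ and $\tau$. We set $\mu=(1-\sqrt\beta)/2$.

\begin{proposition}\label{upper}
Let $\tau>0$. Every solution satisfies
\begin{equation}\label{up}
f(t,v)\le C\jap v^\kappa e^{-J(t-\tau,r)},\qquad t\ge\tau,\quad v\in\R^N .
\end{equation}
If $g$ is another solution, $d=\sup_{t\ge\tau}\|f(t)-g(t)\|_{L^\infty}$ and $0<\delta\le1$, then
\begin{equation}\label{stab}
|f-g|\le C_\delta\,d^\mu\jap v^\delta\cA(v)\qquad\text{for }s\ge\tau .
\end{equation}
\end{proposition}

\begin{proof}
Use \eqref{barrier} with $t_1=\tau$ and $\vartheta_1=h=\min\{1,\tau/4,a/8\}$, where $a$ is given by Lemma \ref{reg}. By \eqref{Pb},
\[
J(t-\tau,r)\le S(t,r)\le J(t-\tau/2,r),\qquad S(t,r)\ge h(r-1),
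\]
and $S(\tau,r)\le ar/4$. Applying \eqref{expmom} with some $\theta>\sqrt\beta$, and \eqref{nu}, we find $R$ such that (H) holds for $t\ge\tau$, $r\ge R$. By Lemma \ref{reg}, $f\le CU_0$ at $t=\tau$ and for $r\le R$. Lemmas \ref{super} and \ref{comp} give $f\le CU_0$ everywhere, which proves \eqref{up}.

The difference $W=f-g$ solves
\[
\cP W=Q^+(g,W)-\nu_Wg,
\]
and $|W|\le Cd^\mu U_0^{1-\mu}$. Since $1-\mu>\sqrt\beta$, we have $\int|W|\jap w^2\le Cd^\mu$ and $\cE[|W|]\le Cd^\mu r^{-2}$. Lemma \ref{gain} then gives $|Q^+(g,W)|\le Cd^\mu U_0/P$ for large $r$. Next, $W$ has zero mass and momentum, and
\[
0\le|v-w|-r+\omega\cdot w\le|w|^2/2r .
\]
Hence $|\nu_W|\le Cd^\mu/r$. By Lemma \ref{super}, $|\cP W|\le\cP(C_\delta d^\mu U_\delta)$ for $r\ge R_\delta$. At $t=\tau$ we have $|W|\le Cd^\mu e^{-ar/2}$, and for $r\le R_\delta$ we have $|W|\le Cd^\mu$. Lemma \ref{comp}, applied to $\pm W$, gives $|W|\le C_\delta d^\mu U_\delta$. This implies \eqref{stab}.
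\end{proof}

\section{Asymptotics of the tail}

\begin{theorem}\label{main}
Let $N\ge2$ and $0\le\alpha<1$, and set $\mu_1=\mu/64$. For every solution $f$ there is a continuous function $\Phi:(0,\infty)\times S^{N-1}\to(0,\infty)$ with the following property. For each $\tau>0$, whenever $s=t-\sqrt{|v|}\ge\tau$ and $v\ne0$,
\[
C^{-1}\le\frac{f(t,v)}{\cA(v)}\le C,\qquad
\Big|\frac{f(t,v)}{\cA(v)}-\Phi\Big(s,\frac v{|v|}\Big)\Big|\le C\jap v^{-\mu_1}.
\]
The constant $C$ depends only on $N$, $\alpha$ and $\tau$.
\end{theorem}

\begin{proof}
We may assume that $\tau\le1$. The upper bound is contained in \eqref{up}. The lower bound follows from \eqref{pos} and from Lemma \ref{low}, in which we take $\tau/2$ for both $s_1$ and $\tau$.

To prove convergence, apply Proposition \ref{upper} with $\tau/8$ in place of $\tau$. In the region $s\ge\tau/8$, the profile used in its proof equals $\frac23r^{3/2}$. Thus $F\le C$ there, and $\mathcal R\le Cr^{-2}$ by Lemma \ref{gain}(iii). For $s\ge\tau/4$ and large $r$ we obtain
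\begin{equation}\label{Fest}
|\cM F|\le Cr^{-5/8},\qquad|\nabla F|\le C\sqrt r .
\end{equation}
The second inequality is the interior gradient estimate for the heat equation on a cylinder of radius $r^{-1/2}$, where $f\le C\cA(v)$ and $|Q(f,f)|\le Cr\cA(v)$.

We now regard $F$ as a function of $(r,s,\omega)$. Fix $s_0\ge\tau$ and $\omega_0$, and set
\[
\Psi=(s-s_0)^2+|\omega-\omega_0|^2 .
\]
If $\zeta\in[0,1]$ and $O$ is a rotation, then $g(t,v)=f(t+\zeta,Ov)$ is a solution. By Lemma \ref{reg} it differs from $f$ by at most $C(\zeta+|O-\mathrm{Id}|)^{1/2}$. So \eqref{stab}, with $\delta=\mu_1$, gives
\begin{equation}\label{hold}
|F(r,s,\omega)-F(r,s_0,\omega_0)|\le Cr^{\mu_1}\Psi^{\mu/4}
\end{equation}
for $r\ge1$, $s\ge\tau/4$ and $\Psi\le1$.

Let $r_1$ be large, $F_0=F(r_1,s_0,\omega_0)$, and $0<\eta<1$. We compare $F-F_0$ with
\[
B=C_1r_1^{-\mu_1}+r_1^{1/4}\Psi+r_1^{-1/16}-r^{-1/16}+\eta\log r
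\]
in the domain $D=\{r>r_1,\ |s-s_0|<\tau/2\}$. The boundary of $D$ and the supports of the measures $\tilde j_v$, for $(t,v)\in D$, lie in
\[
D^+=\{r\ge r_1-r_1^{-3/4},\ s\ge\tau/4\}.
\]
We claim that $|F-F_0|\le B$ on $D^+\setminus D$ if $C_1$ is large. Where $\Psi\ge r_1^{-1/8}$, this holds because $F$ is bounded. At the remaining points we have $r\le r_1$, and \eqref{Fest} and \eqref{hold} give
\[
|F-F_0|\le Cr_1^{-1/4}+Cr_1^{\mu_1-\mu/32}\le Cr_1^{-\mu_1}.
\]
Since $r_1^{-1/16}-r^{-1/16}\ge-1/r_1$ on $D^+$, the claim follows.

In $D$, \eqref{Mtest} and \eqref{Fest} yield
\[
\cM B\ge\tfrac1{10}r^{-9/16}-Cr^{-3/4}>|\cM F| .
\]
So $\pm(F-F_0)-B$ cannot have a positive maximum in $D$. It tends to $-\infty$ as $r\to\infty$, and is therefore nonpositive. Letting $\eta\to0$ at $(s,\omega)=(s_0,\omega_0)$, we obtain
\[
|F(r,s_0,\omega_0)-F(r_1,s_0,\omega_0)|\le Cr_1^{-\mu_1},\qquad r\ge r_1 .
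\]
Hence $F(r,\cdot,\cdot)$ converges as $r\to\infty$, uniformly on $\{s\ge\tau\}$ and at the stated rate. We call the limit $\Phi$.
\end{proof}

As a consequence, closeness in $L^1$ implies uniform closeness of the tails.

\begin{corollary}\label{cor}
There is $\mu_2=\mu_2(N,\alpha)>0$ such that any two solutions satisfy
\[
\Big|\frac{f(t,v)}{g(t,v)}-1\Big|\le C\sup_{t'\ge s}\|f(t')-g(t')\|_{L^1}^{\mu_2},\qquad s=t-\sqrt{|v|}\ge\tau .
\]
\end{corollary}

\begin{proof}
After a time shift we may assume that $s=\tau$. Let $d$ be as in Proposition \ref{upper}. By Lemma \ref{reg}, $d\le C\sup_{t'\ge\tau}\|f-g\|_{L^1}^{1/(N+1)}$, and we may assume that $0<d\le1$. Use \eqref{stab} with $\delta=1$ for $r\le r_1$, and Theorem \ref{main} to pass from $r_1$ to larger $r$. This gives $|f-g|/\cA\le C(d^\mu r_1+r_1^{-\mu_1})$. Take $r_1=d^{-\mu/2}$, and recall that $g\ge\cA/C$.
\end{proof}

For instance, if $f$ converges exponentially in $L^1$ to a steady state $f_\infty$, as in \cite{MM}, then $|f/f_\infty-1|\le Ce^{-c(t-\sqrt{|v|})}$ for $s\ge\tau$, with constants which now depend on that convergence.

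We next show that the region in Theorem \ref{main} cannot be enlarged.

\begin{proposition}\label{sharp}
Let $f$ be the solution of \cite{GPV} with initial datum $f_0$.

{\rm(a)} If $f_0\ge c\jap v^{-k}$ for some $k$, then for each fixed $s<0$ we have $f(s+\sqrt r,r\omega)/\cA(r\omega)\to\infty$ as $r\to\infty$.

{\rm(b)} If $f_0\in C_c^\infty$, then $\sup_t\int f(t,v)e^{\theta J_0(t+1,r)}dv<\infty$ for all $\theta<1$, where
\[
J_0(t,r)=\begin{cases}\frac23r^{3/2},&r\le t^2,\\ \frac{r^2}{4t}+\frac{tr}2-\frac{t^3}{12},&r\ge t^2.\end{cases}
\]
\end{proposition}

\begin{proof}
(a) Let $t=s+\sqrt r$ and $r_0=r-t^2\ge|s|\sqrt r$. Apply Lemma \ref{path} from $t_0=0$, for $x\in B(r_0\omega,1)$, with the paths
\[
X_x(t')=(r_0+t'^2)\,\omega+(1-t')_+(x-r_0\omega).
\]
Their cost is $\mathcal L=rt-\frac13t^3+O(\log r)$. Since $\frac23r^{3/2}-rt+\frac13t^3=s^2\sqrt r+\frac13s^3$, we get $f/\cA\ge r^{-C}e^{s^2\sqrt r}$ for large $r$.

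(b) The function $J_0(t,\cdot)$ is a profile and $\partial_tJ_0+(\partial_rJ_0)^2=r$. Apply Proposition \ref{mom} with the slope $\min\{r,\partial_rJ_0(t+1,r)\}$. The minimum modifies the slope only for $r\le1$.
\end{proof}

In case (b) the solution has a finite Gaussian moment at every time. So it admits no lower bound $A(t)e^{-a|v|^{3/2}}$ on all of $\R^N$. Nor does it admit a bound $f\ge c\cA$ in a region $|v|\le(1+\delta)t^2$, $t\ge1$.

\section{The elastic limit}

Recall the definitions \eqref{T}. As $\alpha\to1$ we have $T\to\infty$, and $\eps$ is comparable to $T^{-3/2}$.

\begin{theorem}\label{elastic}
For every $\delta>0$ there are $K<\infty$ and $\alpha_\delta<1$, depending only on $N$ and $\delta$, with the following property. If $\alpha_\delta\le\alpha<1$, every solution satisfies
\[
\big|\log f(t,v)+I_T(|v|)-\kappa\log\jap v\big|\le\delta T^3\qquad\text{for }t\ge\sqrt{|v|}+KT .
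\]
In particular $|\log\Phi(s,\omega)-T^3/6|\le\delta T^3$ for $s\ge KT$.
\end{theorem}

For steady states there is no restriction on $v$. In dimension three, the logarithm of their tail amplitude is thus asymptotic to $\frac{3\pi}8(1-\alpha^2)^{-2}$.

In this section $C$ and $c$ depend only on $N$, and $C_\delta$ also on $\delta$. We always take $\alpha$ as close to $1$ as needed. We begin with the bulk of the distribution. Let $\tilde f(t,v)=T^{N/2}f(Tt,\sqrt Tv)$, and let $\cG$ be the standard Gaussian.

\begin{lemma}\label{bulk}
For each $\eta>0$ there is $K\ge3$ such that, for $\alpha$ close to $1$, all solutions satisfy $\int\tilde f|v|^4\le C$ and $\|\tilde f(t)-\cG\|_{L^1}\le\eta$ for $t\ge K$.
\end{lemma}

\begin{proof}
We have $\partial_t\tilde f=\Delta\tilde f+T^{3/2}Q(\tilde f,\tilde f)$. Let $\Theta=\frac1N\int\tilde f|v|^2$ and $D(g)=\iint gg_*|u|^3$. By the choice of $T$, \eqref{energy} becomes
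\begin{equation}\label{Theta}
\Theta'=2\big(1-D(\tilde f)/D(\cG)\big),
\end{equation}
so $\Theta\le C$ for $t\ge1$. Let $Y_k=\int\tilde f\jap v^k$. Lemma 3.4 of \cite{GPV} gives
\[
\int Q(\tilde f,\tilde f)\jap v^4\le-cY_5+CY_1Y_4
\]
with constants independent of $\alpha$. Since $Y_5\ge Y_4^{5/4}$, we get $Y_4\le C$ for $t\ge2$.

Let $H=\int\tilde f\log\tilde f$ and $\mathcal I=4\int|\nabla\tilde f^{1/2}|^2$, and set
\[
\mathcal D=\frac12\iiint\Big((\tilde f'\tilde f'_*)^{1/2}-(\tilde f\tilde f_*)^{1/2}\Big)^2|u\cdot n|\,dn\,dv\,dv_* .
\]
The entropy identity of \cite[Section 1.4]{GPV}, which is justified by \eqref{pos}, and the inequality $z-1-\log z\ge(\sqrt z-1)^2$ give
\[
H'+\mathcal I+T^{3/2}\mathcal D\le\tfrac12T^{3/2}(\alpha^{-2}-1)\iint\tilde f\tilde f_*|u|\le C,\qquad t\ge1 .
\]
By the logarithmic Sobolev inequality, $\mathcal I\ge ce^{2H/N}$. Hence $|H|\le C$ and $\Theta\ge c$ for $t\ge2$. The relative entropy $\mathcal H$ of $\tilde f$ with respect to the centered Maxwellian of temperature $\Theta$ equals $H+\frac N2\log\Theta$ up to a constant. It therefore satisfies $\mathcal H'\le C$.

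Fix $0<\zeta<1$. Each interval $[t-\zeta,t]$ with $t\ge3$ contains a time at which $\mathcal I+T^{3/2}\mathcal D\le C/\zeta$. Take any sequence of solutions at such times, with $\alpha\to1$. Their square roots are bounded in $H^1$ and their fourth moments are bounded. So a subsequence converges in $L^1_2$, with convergence of the entropy. The limit $g$ satisfies $g'g_*'=gg_*$ almost everywhere for elastic collisions, and is therefore a Maxwellian \cite{V}. Thus $\mathcal H\to0$ uniformly at these times, and $\mathcal H(t)\le C\zeta+o(1)$ for all $t\ge3$.

As $\zeta$ is arbitrary, the Csisz\'ar--Kullback inequality shows that $\tilde f(t)$ is within $o(1)$ in $L^1$ of the Maxwellian of temperature $\Theta(t)$, uniformly for $t\ge3$. By the bound on $Y_4$, \eqref{Theta} becomes $\Theta'=2(1-\Theta^{3/2})+o(1)$. Since $c\le\Theta(3)\le C$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elastic}]
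We may assume that $\delta$ is small, and it suffices to obtain the error $C\delta T^3$. We apply Lemma \ref{bulk} with a number $\eta=\eta(\delta)$ fixed in Steps 1 and 4, and we move the origin of time to $KT$. Thus $E\le CT$ for $t\ge0$. By \eqref{up}, $f$ is $O(e^{-(t+1)r})$ on bounded time intervals, so all the weighted quantities below are finite.

\smallskip
\emph{Step 1. A first exponential moment.}
Choose $\theta\in(\frac12,1)$ with $\theta^{-3}-1\le\delta$, and set
\[
\theta_1=\frac3{4-\theta^3}<1,\qquad S_1(t,r)=\int_0^r\min\{\rho/T,\sqrt\rho,t\}\,d\rho .
\]
Let $K_0=1+\int(1+|v|)e^{\theta_1|v|^2/2}\cG$. We claim that
\begin{equation}\label{first}
\int fe^{\theta_1S_1}\le2K_0,\qquad t\ge0 .
\end{equation}
We use \eqref{Y} with $\varphi=\theta_1S_1$, noting that $\partial_tS_1+(\partial_rS_1)^2\le r$ and $Y(0)=1$. Take $L$ with $2K_0\gamma_0(L)\le\frac{1-\theta_1}4$, and suppose that $Y\le2K_0$.

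Where $\lambda\ge L$ we have $r\ge\sqrt{LT}$, and the bracket in \eqref{Y} is at most $-\frac{1-\theta_1}2\sqrt{LT}$. Where $\lambda<L$, the bracket is at most $N/T+CK_0r$, and $e^\varphi\le\min\{e^{\theta_1r^2/2T},e^L\}$. If $\eta$ is small in terms of $L$, Lemma \ref{bulk} gives
\[
\int_{\lambda<L}fe^\varphi\,(1+r/\sqrt T)\le K_0 .
\]
Hence $Y'\le CK_0^2\sqrt T-\frac{1-\theta_1}2\sqrt{LT}\,(Y-K_0)$. For large $L$ this is negative at $Y=2K_0$, which proves \eqref{first}.

\smallskip
\emph{Step 2. A sharper weight.}
Let $\Lambda=\Lambda_0T^{3/2}$, where $\Lambda_0$ is a large multiple of $K_0$. Define
\[
p(r)=\begin{cases}\theta r/T,&r\le T^2/4,\\ \min\{\theta r/T,\ \sqrt r-\Lambda/r\},&r\ge T^2/4,\end{cases}
\]
and $\vartheta(t)=\max\{t/2,\,t-T/4\}$. For large $T$, the function $\varphi$ with slope $P=\min\{p,\vartheta\}$ is a profile. For $\rho\le r$ we have $\partial_rS_1(t,\rho)\ge P(t,r)\min\{\rho/(\theta r),\sqrt{\rho/r}\}$. Integration in $\rho$ gives $\lambda/2\le\theta_1S_1$, so $Y_*\le2K_0$ by \eqref{first}.

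We claim that $\Sigma=r-P^2-\partial_t\varphi$, which is nonnegative, satisfies
\begin{equation}\label{slack}
\Sigma P\ge\Lambda/2\qquad\text{where }\lambda\ge\delta T^3 .
\end{equation}
First, $p\,(r-p^2)\ge\Lambda/2$ whenever $rp\ge\min\{\delta,\frac1{64}\}T^3$. Indeed, if $p\ge\sqrt r/2$, then $r\ge T^2/4$ and $r-p^2\ge\Lambda/\sqrt r$. Otherwise $p\,(r-p^2)\ge\frac34rp$. This proves \eqref{slack} where $P=p$. Now let $r>r_\vartheta$, where $p(r_\vartheta)=\vartheta$, so that $\partial_t\varphi=\vartheta'\,(r-r_\vartheta)$. If $\vartheta>T/4$, then $\Sigma=r_\vartheta-\vartheta^2$ and $r_\vartheta\vartheta\ge T^3/64$, and the previous case applies at $r_\vartheta$. If $\vartheta<T/4$, then $\vartheta'=\frac12$ and $r_\vartheta\ge4\vartheta^2$, so $\Sigma\ge r/2$. The claim is proved.

The other terms of the bracket in \eqref{Y} are at most $(N+CK_0/\eps)/P$. Hence the bracket is nonpositive where $\lambda\ge\delta T^3$. Elsewhere $\varphi\le\delta T^3$ and the bracket is at most $N/T+CK_0r$. Therefore
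\begin{equation}\label{second}
Y(t)=\int fe^\varphi\le(1+t)\,e^{2\delta T^3}.
\end{equation}

\smallskip
\emph{Step 3. A pointwise upper bound.}
Fix $t^*\ge3$ and set $g=fe^\varphi\jap v^{-N}$. For $t\ge2$ we have $P\ge\min\{r/2T,1\}$, so $\jap w^{N+1}e^{\sqrt\beta\varphi}\le T^Ce^\varphi$. By \eqref{strong} and \eqref{sub},
\[
Q^+(f,f)\,e^\varphi\jap v^{-N}\le T^CY\jap v\,\|g\|_{L^\infty}.
\]
Since $\partial_tf-\Delta f\le Q^+(f,f)$, the local estimate for subsolutions of the heat equation gives
\[
f(t,v)\le C\varrho^{-N}\sup_{t-\varrho^2\le t'\le t}\int_{B(v,\varrho)}f(t')+C\varrho^2\sup Q^+(f,f).
\]
The last supremum is over the cylinder $[t-\varrho^2,t]\times B(v,\varrho)$. For $2<t\le t^*$ we take
\[
\varrho^2=\frac{t-2}{B\jap v},\qquad B=T^{C_1}(1+t^*)^2e^{2\delta T^3},
\]
with $C_1=C_1(N)$ large. As $0\le\partial_t\varphi\le r$ and $P\le\sqrt r$, the weight $e^\varphi\jap v^{-N}$ varies by a bounded factor on the cylinder. By \eqref{second}, the finite quantity $X=\sup_{2<t\le t^*}(t-2)^{N/2}\|g(t)\|_{L^\infty}$ satisfies $X\le CB^N+X/2$. Thus $f(t^*,v)\le CB^N\jap v^Ne^{-\varphi(t^*,r)}$.

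The origin of time in Steps 1--3 may be moved to any later instant. Given $t\ge T$ and $v$, we move it to $t-t^*$, where $t^*=\min\{t,\sqrt r+T\}$. Then $\vartheta(t^*)\ge\min\{t-T,\sqrt r\}$, and
\[
\varphi(t^*,r)\ge S_1(t-T,r)-\tfrac16(\theta^{-3}-1)T^3-\Lambda\log\jap v .
\]
We conclude that
\begin{equation}\label{upT}
\log f(t,v)\le-S_1(t-T,r)+C\delta T^3+C_\delta T^{3/2}\log\jap v,\qquad t\ge T .
\end{equation}
Here $S_1(t-T,r)=I_T(r)$ if $t\ge\sqrt r+T$, and in all cases $S_1\ge J-T^3/6$.

\smallskip
\emph{Step 4. A lower bound.}
In this paragraph and the next we measure velocities in units of $\sqrt T$ and time in units of $1/\sqrt T$. The equation is then \eqref{be} with diffusion coefficient $T^{-3/2}\le1$, and the energy is at most $C$. Suppose that $r$ is large, $\zeta\le\frac14$, and each ball $B(r\omega,\zeta r)$ has mass at least $b$ from some time on. Write a unit vector $\omega$ as $(\omega_1+\omega_2)/\sqrt2$ with $\omega_1,\omega_2$ orthonormal. Take
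\[
v\in B(r\omega_1,\zeta r),\qquad v_*\in B(r\omega_2,\zeta r),\qquad|n-\omega_2|\le1/r .
\]
Then $|u\cdot n|\ge r/4$. For $\eps=0$ and $n=\omega_2$, the velocity $v'$ is $v$ with its $\omega_2$-component replaced by that of $v_*$, so $|v'-\sqrt2r\omega|\le\sqrt2\zeta r$. In general
\[
|v'-\sqrt2\,r\omega|\le\sqrt2\,\zeta r+C(\eps r+1).
\]
Hence $Q^+(f,f)$ gives mass at least $cr^{2-N}b^2$ to this ball. During a time $1/r$, a Brownian particle started in the ball and killed at the rate $\nu$ survives, and moves by less than $1$, with probability at least $c$. By Duhamel's formula, the hypothesis holds after an additional time $1/r$ with $(r,\zeta,b)$ replaced by
\[
\big(\sqrt2\,r,\ \ \zeta+C(\eps+1/r),\ \ r^{-N}b^2\big).
\]

We start from $r_0\in[R_*,\sqrt2R_*]$ and $\zeta_0=1/r_0$, where $R_*=R_*(\delta)$ is large. If $\eta$ is small, Lemma \ref{bulk} allows $b_0=\exp(-\frac12(r_0+1)^2-C)$. We iterate as long as $r_j=2^{j/2}r_0\le T^{3/2}$. Then
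\[
\zeta_j\le\frac C{R_*}+C\eps\log T\le\delta,\qquad
\frac{-\log b_j}{r_j^2}\le\frac{-\log b_0}{r_0^2}+\frac{C\log r_0}{r_0^2}\le\frac12+\delta,
\]
and the total time used is less than $1$.

In the original units this gives
\[
\int_{B(v,\delta T^2)}f(t)\ge e^{-I_T(r)-\delta T^3},\qquad r\le T^2,\quad t\ge1 .
\]
For $r\le R_*\sqrt T$ the inequality holds because the ball carries half of the mass. Lemma \ref{path}, with straight paths of duration $\delta T$, now yields $\log f\ge-I_T(r)-C\delta T^3$ for $r\le T^2$ and $t\ge T$.

For $r>T^2$ we use Lemma \ref{path} once more, starting from the points $x\in B(T^2\omega,1)$ with $|x|\le T^2$. The path goes straight to $T^2\omega$ in unit time, and then follows $(T+t')^2\omega$ for $0\le t'\le\sqrt r-T$. Its cost is $\frac23(r^{3/2}-T^3)+O(T^2+\log r)$. Altogether,
\begin{equation}\label{lowT}
\log f(t,v)\ge-I_T(r)-C\delta T^3-C\log\jap v,\qquad t\ge\sqrt r+T .
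\end{equation}

\smallskip
\emph{Step 5. Very large velocities.}
Let $R=T^{32}$. For $r\le R$ the theorem follows from \eqref{upT} and \eqref{lowT}. For $r\ge R$ we use the profile \eqref{barrier} with
\[
h=1,\qquad\vartheta_1=\sqrt R,\qquad t_1=\sqrt R+T+3 .
\]
By \eqref{Pb} we have $S(t,r)\le J(t-T,r)$, and $S(t,|w|)\ge T^2|w|/2$ for $|w|\ge T^4$. Since $1-\sqrt\beta\ge cT^{-3/2}$, \eqref{upT} gives $f(t,w)e^{\sqrt\beta S(t,|w|)}\le e^{-|w|}$ for $|w|\ge T^4$. Together with $\nu-r\le CT/r$, this shows that (H) holds for $r\ge R$, $t\ge t_1$.

By \eqref{upT}, the inequality
\[
f\le e^{T^3/6+C\delta T^3}\,U_0
\]
holds for $r\le R$, $t\ge t_1$. It also holds at $t=t_1$, because $J(t_1-T,r)-S(t_1,r)\ge(r-2R)_+$ absorbs the logarithmic term. By Lemmas \ref{super} and \ref{comp} it holds for all $t\ge t_1$. If $r\ge R$ and $s\ge T+4$, then $\vartheta\ge\sqrt r$ in \eqref{barrier}, so $U_0\le2\cA$.

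Finally, \eqref{lowT} allows us to apply Lemma \ref{low} with $s_1=T+4$, $\tau=1$ and $c_0=e^{T^3/6-C\delta T^3}$. We obtain
\[
\big|\log(f/\cA)-T^3/6\big|\le C\delta T^3,\qquad r\ge R,\quad s\ge T+5 .
\]
This is the assertion for $r\ge R$. Returning to the initial origin of time, we have proved the theorem with $K+2$ in place of $K$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{main} gives the tail of every solution for $s>0$, and Proposition \ref{sharp} shows that it does not extend to $s<0$. We have not treated the borderline $s=0$. In Theorem \ref{elastic} the error $o(T^3)$ is not quantified. The theorem is therefore informative at speeds of order $T^2$ and above, where the transition takes place, and it does not describe the initial relaxation, whose duration is of order $T$.

We have neither used nor proved uniqueness of the steady state or convergence to it. Theorem \ref{main} does show that all steady states, and all solutions behind the front, are comparable up to a constant factor. By Corollary \ref{cor}, any convergence result in $L^1$ carries over to the ratio $f/f_\infty$, uniformly as $t-\sqrt{|v|}\to\infty$.

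\end{document}
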